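\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title{Translation lengths in groups of $C^1$ diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\inv}{^{-1}}
\newcommand{\id}{{\rm id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{{\rm Diff}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}
A $C^1$ diffeomorphism with a non-zero Lyapunov exponent is undistorted in every finitely generated group of $C^1$ diffeomorphisms containing it. This paper is concerned with the converse problem. We solve it for spheres of dimension at least four, by showing that the speed at which the powers of a diffeomorphism move off to infinity in the diffeomorphism group is, up to a multiplicative constant, the largest absolute value of its Lyapunov exponents.

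\subsection{Diffeomorphism groups and distortion}
Let $M$ be a closed Riemannian manifold and $\Diff^1_0(M)$ the identity component of its Polish group of $C^1$ diffeomorphisms. Fix a sufficiently small symmetric identity neighbourhood $U$. Subdividing geodesic isotopies, one sees that $U$ is contained in a finite power of every other identity neighbourhood. So the word length $\ell$ with respect to $U$ is, up to multiplicative constants, independent of $U$. It defines the quasi-isometry type of $\Diff_0^1(M)$ in the sense of C. Rosendal \cite{rosendal}. The {\em translation length} of $f$ is
$$
\tau(f)=\lim_{k\to\infty}\frac{\ell(f^k)}k.
$$
There is also a purely algebraic notion. An element $f$ of a group is {\em distorted} if it lies in the subgroup generated by some finite set $S$ and the associated word length satisfies $|f^k|_S=o(k)$. By subadditivity, it suffices to check this along a subsequence. Elements of finite order count as distorted.

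On the dynamical side, we set
$$
K(f)=\max\big\{\norm{Df}_\infty,\norm{Df\inv}_\infty\big\},\qquad \lambda(f)=\lim_{k\to\infty}\frac{\log K(f^k)}k.
$$
Then $\lambda(f)$ is the supremum of the absolute values of the Lyapunov exponents of all ergodic $f$-invariant probability measures \cite{schreiber}. Since $\ell$ and $\log K$ are subadditive and $K$ is bounded on $U$,
$$
f\text{ is distorted in }\Diff_0^1(M)\;\Longrightarrow\;\tau(f)=0\;\Longrightarrow\;\lambda(f)=0.
$$

Let us review what is known in the opposite direction. For the circle, M. P. Cohen \cite{cohen} showed that the logarithm of the derivative determines the quasi-isometry type of the group, so that $\tau$ and $\lambda$ are comparable. Even there, whether $\lambda(f)=0$ implies distortion is recorded as unknown by H. Eynard-Bontemps and A. Navas \cite{EN}. On the $2$-sphere this implication is false, by work of J. Franks and M. Handel \cite{FH}.

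As for positive results, D. Calegari and M. Freedman \cite{CF} proved that rotations of spheres are distorted. A. Avila \cite{avila}, for the circle, and E. Militon \cite{militon}, in general, extended this to smooth diffeomorphisms whose powers accumulate at the identity in the $C^\infty$ topology. More recently, Eynard-Bontemps and Militon \cite{EM} characterised the distorted elements among smooth diffeomorphisms of the circle as those having conjugates arbitrarily close to isometries. In dimension one, the answer depends on the regularity \cite{navas}, and the methods available in finite regularity lose derivatives \cite{EN}.

\subsection{Main results}
Our first result computes translation lengths. Nothing is assumed about the modulus of continuity of the derivative, nor about recurrence.

\begin{thm}\label{translation}
For every $n\geqslant 4$, there is a constant $C$ so that
$$
\frac 1C\,\lambda(f)\leqslant\tau(f)\leqslant C\,\lambda(f)
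$$
for all $f\in\Diff_0^1(S^n)$.
\end{thm}

The proof gives enough control on the words involved to transfer them to finitely generated subgroups. This settles the distortion problem in these groups and shows that no other length function, continuous or not, can supply a further obstruction.

\begin{thm}\label{distortion}
Let $n\geqslant 4$.
\begin{enumerate}
\item An element of $\Diff_0^1(S^n)$ is distorted if and only if all its Lyapunov exponents vanish for every invariant probability measure.
\item For every isometric action of the abstract group $\Diff_0^1(S^n)$ on a metric space $(X,d)$, there is a constant $C$ so that $\lim_k \frac 1kd(f^kx,x)\leqslant C\lambda(f)$ for all $f$ and $x$.
\end{enumerate}
\end{thm}

The same method applies to a factorisation problem. A. Fletcher and V. Markovic \cite{FM} proved that every $C^1$ diffeomorphism of a sphere is a finite composition of $(1+\eps)$-bi-Lipschitz homeomorphisms. For $C^2$ diffeomorphisms, we find the order of magnitude of the number of factors needed.

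\begin{thm}\label{factorisation}
Let $n\geqslant 4$, $N\geqslant 2$ and $0<\eps\leqslant 1$. Suppose $g$ is an orientation-preserving $C^2$ diffeomorphism of $S^n$ so that $g$ and $g\inv$ have $C^2$ norm at most $N$. Then $g$ is a composition of at most $C\eps\inv\log N$ homeomorphisms that are $(1+\eps)$-bi-Lipschitz, where $C$ depends only on $n$.
\end{thm}

M\"obius dilations show that this order is optimal. By contrast, M. Freedman and Z.-X. He \cite{FHe} showed that, for planar logarithmic spirals, the number of factors grows at least linearly with the Lipschitz constant.

All three theorems rest on one estimate: conjugating a certain fixed diffeomorphism $t$ by a diffeomorphism $g$ of complexity $N$ produces an element of length $O(\log N)$. To prove it, we cut $t$ into boundedly many pieces, each supported in a disjoint union of tubes, and make the tubes very thin. Then only the behaviour of $g$ near a family of arcs matters, and arcs in general position are straightened by boundedly many shears. The hypothesis $n\geqslant 4$ is used only in the treatment of these arcs. In dimension three they can be knotted, and we have to leave the following open.

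\begin{prob}
Is every $f\in\Diff_0^1(S^3)$ with $\lambda(f)=0$ distorted?
\end{prob}

\section{Short diffeomorphisms}
From now on, $n\geqslant 4$ is fixed and our objects depend on a real parameter $N\geqslant 2$. A quantity is {\em polynomial} if it is at most $N^C$, and a positive number is {\em moderate} if both it and its reciprocal are polynomial. In statements involving these terms or the symbol $O(\cdot)$, the constants in the conclusion depend only on $n$ and on the constants in the hypotheses. For families of objects, the constants are common to all members.

A smooth map between Euclidean spaces is {\em tame} if its value at $0$ and the supremum norms of its derivatives of each order $r\geqslant 1$ are polynomial, the exponent being allowed to depend on $r$. We use the same word for maps defined on intervals or spheres. A {\em tame diffeomorphism} is an orientation-preserving diffeomorphism which is tame together with its inverse. It has {\em polynomial support} if it is supported in a ball of polynomial radius about $0$.

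In each dimension $d$, we fix smooth functions $\chi,\theta\colon\R^d\to[0,1]$ as follows. The function $\chi$ equals $1$ on $[-1,1]^d$ and is supported in $(-2,2)^d$, while $\theta$ is supported in $(-1,1)^d$ and its integer translates sum to $1$. We write $[a,b]=aba\inv b\inv$.

\begin{defi}
A compactly supported $C^1$ diffeomorphism $h$ of $\R^n$ is {\em small} if $\norm{Dh^{\pm1}-I}_\infty\leqslant\frac12$. For a closed ball $B$, let $|h|_B$ be the least number of small diffeomorphisms supported in $B$ with product $h$. We say that $h$ is {\em short} if $|h|_B=O(\log N)$ for some ball $B$ of polynomial radius about $0$.
\end{defi}

Inverses and products of boundedly many short diffeomorphisms are short. If $v$ is compactly supported and $\norm{Dv}_\infty\leqslant\frac13$, then $\id+v$ is small. Also, the time $T$ map of a compactly supported smooth vector field with Lipschitz constant $L$ is a product of $O(1+LT)$ small diffeomorphisms.

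We shall constantly use that a conjugate $ehe\inv$ depends only on the restriction of $e$ to the support of $h$. Call a diffeomorphism $e$ of $\R^n$ {\em admissible} if, on each ball of polynomial radius about $0$, both $e$ and $e\inv$ agree with short diffeomorphisms. Products of boundedly many admissible maps are admissible, and conjugation by admissible maps preserves shortness. A {\em shear} is a map that adds to one coordinate a function of the others.

\begin{lemma}\label{shears}
Tame affine diffeomorphisms and tame shears are admissible.
\end{lemma}

\begin{proof}
Suppose $A$ is linear, $\det A>0$ and $\norm{A^{\pm1}}\leqslant K$. Write $A=e^Xe^Y$, where $X$ is skew with $\norm X\leqslant \pi$ and $Y$ is symmetric with $\norm Y\leqslant\log K$. The flows of the fields $\chi(x/KR)Xx$ and $\chi(x/KR)Yx$ show that
\begin{equation}\label{linear}
\begin{gathered}
\text{$A$ agrees on the ball of radius $R$ with a product of $O(\log 2K)$}\\
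\text{small diffeomorphisms supported in a ball of radius $O(KR)$.}
\end{gathered}
\end{equation}
For the translation by $b$, use the field $\chi(x/(R+|b|))b$, which has bounded Lipschitz constant.

Now consider the shear $x\mapsto x+\phi(x)e_i$, where $\phi$ is tame and independent of $x_i$, and a ball of polynomial radius $R$. Conjugating by the linear map that multiplies $x_i$ by $\delta\leqslant 1$ replaces $\phi$ by $\delta\phi$, and this linear map sends the ball into itself. For a suitable moderate $\delta$, the map $x\mapsto x+\delta\chi(x/R)\phi(x)e_i$ is small. So the claim follows from the affine case.
\end{proof}

A family of sets is {\em separated} if, for some moderate $r$, its members lie in distinct cubes $z+[-2r,2r]^n$ whose centres $z$ are of polynomial size and belong to a single coset of $10r\Z^n$. The next lemma says that words with separated supports may be executed simultaneously.

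\begin{lemma}\label{parallel}
If $(h_\alpha)$ is a family of short diffeomorphisms with separated supports, then $\prod_\alpha h_\alpha$ is short.
\end{lemma}

\begin{proof}
Number the cubes by $\alpha=1,\ldots,p$ and note that $p$ is polynomial. Each $h_\alpha$ is a product of $O(\log N)$ small diffeomorphisms supported within a polynomial distance $R_0$ of the centre of its cube. Let $R=3R_0+10r$.

We move the cubes apart by tame shears that restrict to translations on each cube. The projections of two cubes along $e_1$ are either equal or at distance at least $6r$. So a shear in the first coordinate makes the first coordinates of all centres differ pairwise by at least $10r$. Shearing each remaining coordinate by a function of the first, and then the first by a function of the second, we bring the centre of the $\alpha$th cube to $\alpha R\cdot(1,\ldots,1)$.

Let $e$ be the resulting admissible map. Then $eh_\alpha e\inv$ is a translate of $h_\alpha$, and the corresponding translated words are supported in pairwise disjoint balls. A finite product of disjointly supported small diffeomorphisms is small. Multiplying the words letter by letter, we thus see that $e(\prod h_\alpha)e\inv$ is short.
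\end{proof}

\begin{lemma}\label{local}
For every tame diffeomorphism $g$ of $\R^n$, there is a moderate $\rho_0$ with the following property. If $(h_\alpha)$ is a family of short diffeomorphisms whose supports are separated and of diameter at most $\rho_0$, then $g(\prod_\alpha h_\alpha)g\inv$ is short.
\end{lemma}

\begin{proof}
Let $A$ be the affine approximation of $g$ at a point $x_0$ of polynomial size and put $e=A\inv g$. The second derivative of $e$ has a polynomial bound $P$ independent of $x_0$. By Taylor's formula, $\chi((x-x_0)/w)(e(x)-x)$ has derivative $O(Pw)$. Hence, for some moderate $w$ independent of $x_0$, the map $e$ agrees with a small diffeomorphism on the ball of radius $w$ about $x_0$. So $g$ agrees there with a short one.

Choose a moderate $\delta$ so that $g\inv$ maps every cube of side $4\delta$ into a ball of radius $w$. Then choose $\rho_0$ so that $g$ maps sets of diameter $\rho_0$ to sets of diameter at most $\delta$. For each $\alpha$, pick $z(\alpha)\in\delta\Z^n$ with
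$$
g({\rm supp}\,h_\alpha)\subseteq z(\alpha)+[-2\delta,2\delta]^n,
$$
and let $h_z$ be the product of the $h_\alpha$ with $z(\alpha)=z$. By Lemma \ref{parallel}, $h_z$ is short. As it is supported in a ball of radius $w$, also $gh_zg\inv$ is short. It remains to apply Lemma \ref{parallel} to the $gh_zg\inv$, once for each of the $10^n$ cosets of $10\delta\Z^n$ in $\delta \Z^n$.
\end{proof}

Note that $\rho_0$ depends only on $g$ and not on the constants witnessing that the $h_\alpha$ are short.

\section{Curves in general position}
The preceding proof used that a tame diffeomorphism agrees with a short one near a point. We now prove the same near a large family of segments. Points of $\R^n$ will be written $(x,y)\in\R\times\R^{n-1}$. The first step is a quantitative version of the classical straightening of embeddings by generic projections, for which see S. Kaliman \cite{kaliman}.

\begin{lemma}\label{straight}
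Let $J\subseteq\R$ be a finite union of non-degenerate compact intervals, contained in $[-R,R]$ with $R$ polynomial. Suppose $\gamma\colon\R\to\R^n$ is tame and, for some moderate $\eps$,
$$
|\gamma(s)-\gamma(s')|\geqslant\eps|s-s'|\qquad\text{for all }s,s'\in J.
$$
Then there is an admissible tame diffeomorphism $c$ with $c(\gamma(s))=(s,0)$ for all $s\in J$.
\end{lemma}

\begin{proof}
The difference quotient $\int_0^1\gamma'(s'+u(s-s'))\,du$ has norm at least $\eps$ on $J\times J$. Its normalisation is therefore a $P$-Lipschitz map $J\times J\to S^{n-1}$ with $P\geqslant 1$ polynomial. Let $\Sigma$ consist of the values of this map and their negatives. Covering $J\times J$ by $O(R^2\nu^{-2})$ sets of diameter $\nu$, we find that the $P\nu$-neighbourhood of $\Sigma$ has measure
$$
O\big(R^2\nu^{-2}(P\nu)^{n-1}\big).
$$
As $n\geqslant4$, this is less than the measure of $S^{n-1}$ for some moderate $\nu$. After a rotation, we may thus suppose that $e_1$ is at distance at least $P\nu$ from $\Sigma$. Writing $\gamma=(\gamma_1,\eta)$, we get $|\eta(s)-\eta(s')|\geqslant\eps'|s-s'|$ on $J$, with $\eps'$ moderate.

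We claim that there is a tame $\phi\colon\R^{n-1}\to\R$ with $\phi(\eta(s))=s-\gamma_1(s)$ for $s\in J$. Given $s_0\in J$, the function $s\mapsto\langle\eta(s),\eta'(s_0)\rangle$ has derivative at least $\eps'^2/2$ on an interval of moderate radius $\nu'$ about $s_0$. Its inverse $\iota$ has polynomially bounded derivatives. Composing $y\mapsto\iota(\langle y,\eta'(s_0)\rangle)$ with $s\mapsto s-\gamma_1(s)$ gives a function on a ball about $\eta(s_0)$ of moderate radius, which we take less than $\eps'\nu'$. This function has the required value at every point of $\eta(J)$ in the ball, since such a point has parameter within $\nu'$ of $s_0$. The local solutions are patched together by the partition of unity $\theta(y/\delta-j)$, $j\in\Z^{n-1}$, for a sufficiently small moderate $\delta$.

Now let $c$ be the shear $(x,y)\mapsto(x+\phi(y),y)$ followed by $(x,y)\mapsto(x,y-\eta(x))$. The latter is a product of $n-1$ shears.
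\end{proof}

Next, we deal with the normal derivative along the curve. It may rotate a polynomial number of times, but this costs very little.

\begin{lemma}\label{matrices}
Let $c>0$ be a constant. Suppose $A$ is a tame map from an interval of bounded length to ${\rm GL}^+_{n-1}(\R)$ and that $x\mapsto A(x)\inv$ is tame. Then $A$ is a pointwise product of $O(\log N)$ tame maps $A_i$ with $\norm{A_i-I}_\infty\leqslant c$.
\end{lemma}

\begin{proof}
Since $e^X=(e^{X/m})^m$, it suffices to write $A$ as a product of boundedly many $e^X$, where $X$ is tame and $\norm X_\infty=O(\log N)$. In the polar decomposition $A=Qe^Y$, the map $Y=\frac12\log(A^TA)$ is of this kind, as one sees from the Cauchy integral for the logarithm. So only the tame rotation $Q$ remains.

Suppose $Q$ takes values in ${\rm SO}(q)$, where $3\leqslant q\leqslant n-1$. The curve $u=Qe_q$ in $S^{q-1}$ has polynomial length and therefore misses a ball of moderate radius about some point $-v$. If $\beta(x)<\pi$ is the angle between $u(x)$ and $v$, then
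$$
X=\frac{\beta}{\sin\beta}\,(vu^T-uv^T)
$$
is tame, has norm at most $\pi$ and satisfies $e^Xu=v$. Multiplying $Q$ by $e^X$ and by a constant rotation, we obtain a map into ${\rm SO}(q-1)$.

We may therefore suppose that $Q(x)$ is the rotation of ${\rm span}(e_1,e_2)$ by a tame angle $\beta(x)$. Put $u=\cos(\beta/2)e_1+\sin(\beta/2)e_2$. As $n-1\geqslant 3$, we can write $Q$ as a product of two half-turns,
$$
Q=\exp\big(\pi(e_3u^T-ue_3^T)\big)\exp\big(\pi(e_3e_1^T-e_1e_3^T)\big),
$$
which finishes the proof.
\end{proof}

\begin{prop}\label{segments}
Let $y_1,\ldots,y_p\in\R^{n-1}$ be points of polynomial size whose mutual distances are bounded below by a moderate number, and put $\Gamma=[-1,1]\times\{y_1,\ldots,y_p\}$. Then every tame diffeomorphism $g$ of $\R^n$ agrees with a short diffeomorphism on the $w$-neighbourhood of $\Gamma$, for some moderate $w$.
\end{prop}

\begin{proof}
For $a\leqslant 3$, let $J_a=\bigcup_{i=1}^p[10i-a,10i+a]$. Choose a tame $\gamma$ with $\gamma(10i+s)=(s,y_i)$ for $|s|\leqslant3$. Lemma \ref{straight} applies to both $\gamma$ and $g\circ \gamma$ on $J_3$ and gives maps $c_1$ and $c_2$. As these are admissible and tame, it suffices to prove that $G=c_2gc_1\inv$ agrees with a short diffeomorphism on a neighbourhood of $J_1\times\{0\}$ of moderate width. Note that $G$ fixes $J_3\times\{0\}$ pointwise.

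Consider first a map $e$ that fixes $J_2\times\{0\}$ pointwise, satisfies $\norm{De-I}\leqslant c$ along this set and has second derivative at most a polynomial $P$ on a neighbourhood of moderate width. Multiply $e-\id$ by $\chi(y/w)\sum_i\chi(x-10i)$, where we may suppose that $\chi=1$ on $[-\frac32,\frac32]$ in the variable $x$. The product has derivative $O(c+Pw)$. So, if $c$ is a sufficiently small dimensional constant, then $e$ agrees with a small diffeomorphism on a neighbourhood of $J_1\times\{0\}$ of moderate width.

Now, for $x\in J_3$,
$$
DG(x,0)=\begin{pmatrix}1&b(x)\\0&A(x)\end{pmatrix},\qquad\det A(x)>0.
$$
Conjugating by $(x,y)\mapsto(x,\delta y)$ multiplies $b$ by $\delta$ and leaves $A$ unchanged. So we may assume that $|b|\leqslant c$. Let $L(x,y)=(x,A(x)y)$. The previous paragraph applies to $L\inv G$. By Lemma \ref{matrices}, used on each interval of $J_3$, the map $L$ is a product of $O(\log N)$ maps $(x,y)\mapsto(x,A_i(x)y)$, to which it applies as well. The product of the resulting $O(\log N)$ small diffeomorphisms agrees with $G$ on a neighbourhood whose width is smaller by a factor $2^{O(\log N)}$, and hence still moderate.
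\end{proof}

\section{Commutators and isotopies}

\subsection{Conjugates of a fixed diffeomorphism}
Fix a non-zero smooth vector field $X=a(x)b(y)\partial_x$ supported in $(-1,1)^n$ and let $t\neq\id$ be its time one map.

\begin{thm}\label{conjugates}
If $g$ is a tame diffeomorphism of $\R^n$, then $gtg\inv$ is short.
\end{thm}

\begin{proof}
Let $\rho_0$ be given by Lemma \ref{local} and pick a moderate $\rho\leqslant\min\{1,\rho_0/4\sqrt n\}$. The fields $\theta(y/\rho-j)X$, $j\in\Z^{n-1}$, commute and have sum $X$. Grouping them by the class of $j$ modulo $10$, we write $t$ as a product of $10^{n-1}$ diffeomorphisms. It suffices to treat one of them, that is, the time one map $t'$ of
$$
X'=\sum_{j\in E}\theta(y/\rho-j)X,
$$
where $E$ is the set of those $j$ in one class for which the summand is non-zero. Under $(x,y)\mapsto(\rho x,y)$, the field $X'$ becomes a field with bounded Lipschitz constant. So $t'$ is short.

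The support of $t'$ lies in the tubes $[-1,1]\times(\rho j+[-\rho,\rho]^{n-1})$, $j\in E$. Let $\Gamma$ be the union of their axes and let $w$ be given by Proposition \ref{segments}. To make the tubes thinner than $w$, consider the fields
$$
Z_{ij}(x,y)=-\theta(x/\rho-i)\,\chi(y/\rho-j)\cdot(0,y-\rho j),\qquad i\in\Z,\; |i|\leqslant 2/\rho,\; j\in E.
$$
They have bounded Lipschitz constants. They also commute, since for equal $j$ they are multiples of one field by functions of $x$, and for distinct $j$ their supports are disjoint. The time $T$ map $\kappa$ of their sum contracts each tube towards its axis by the factor $e^{-T}$. So, for some $T=O(\log N)$, the diffeomorphism $h=\kappa t'\kappa\inv$ is supported in the $w$-neighbourhood of $\Gamma$.

The time $T$ map of each $Z_{ij}$ is short and supported in the cube $(\rho i,\rho j)+[-2\rho,2\rho]^n$. For $i$ in a fixed class modulo $10$, these cubes are separated. Thus $\kappa$ and $g\kappa g\inv$ are short by Lemmas \ref{parallel} and \ref{local}. In particular, $h$ is short and, by the choice of $w$, so is $ghg\inv$. Therefore,
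$$
gt'g\inv=(g\kappa g\inv)\inv\cdot ghg\inv\cdot g\kappa g\inv
$$
is short.
\end{proof}

We pass to commutators by the standard displacement argument, which goes back to R. D. Anderson \cite{anderson}.

\begin{cor}\label{commutators}
If $f$ and $g$ are tame diffeomorphisms with polynomial support, then $[f,g]$ is short.
\end{cor}

\begin{proof}
After conjugating by a tame affine map, we may suppose that $f$ and $g$ are supported in a fixed ball that is disjoint from its image under $t$. Then $tf\inv t\inv$ commutes with both $f$ and $g$, whence
$$
[f,g]=[[f,t],g]=ftf\inv\cdot t\inv\cdot gtg\inv\cdot(gf)t\inv(gf)\inv.
$$
Each of the four factors is short.
\end{proof}

The next step uses an identity familiar from the work of D. Burago, S. Ivanov and L. Polterovich \cite{BIP}. Suppose $r_0=\id,r_1,\ldots,r_p$ are supported in the closed unit ball, which from now on is denoted by $B$, and put $s_j=r_jr_{j-1}\inv$. Write $h^{(j)}$ for the conjugate of $h$ by the translation by $3je_1$. Let $T$ be a small diffeomorphism obtained by cutting off the translation by $3e_1$ at scale $O(p)$, so that it agrees with this translation on $(3p+1)B$. Then
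\begin{equation}\label{conveyor}
\Phi=r_p^{(p)}\,[R,T],\qquad\text{where}\quad\Phi=\prod_{j=1}^ps_j^{(j)}\quad\text{and}\quad R=\prod_{j=0}^{p-1}r_j^{(j)}.
\end{equation}
Indeed, $r_p^{(p)}R=\prod_{j=1}^pr_j^{(j)}$, while $TRT\inv=\prod_{j=1}^pr_{j-1}^{(j)}$.

A family $(g_s)_{s\in[0,1]}$ of orientation-preserving diffeomorphisms will be called {\em tame} if the maps $(s,x)\mapsto g_s^{\pm1}(x)$ are.

\begin{cor}\label{isotopies}
Suppose $(g_s)$ is a tame family of diffeomorphisms of $\R^n$ with polynomial support and $g_0=\id$. Then $g_1$ is short.
\end{cor}

\begin{proof}
By rescaling, assume that the supports lie in $B$. Set $r_j=g_{j/p}$, where $p$ is polynomial and so large that all $s_j$ are small. In (\ref{conveyor}), $\Phi$ is then small, while $R$ and $T$ are tame with polynomial support. So $r_p^{(p)}$ is short by Corollary \ref{commutators}, and hence so is $r_p=g_1$.
\end{proof}

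\subsection{Diffeomorphisms of the sphere}
Cover $S^n$ by the two stereographic charts centred at antipodal points $\pm o$. A diffeomorphism of $S^n$ is {\em short} if it is a product of boundedly many diffeomorphisms, each short in one of these charts. Let $H\in\Diff_0^1(S^n)$ be the M\"obius map given by $x\mapsto2x$ in the first chart. By rescaling, each of these factors has the form
\begin{equation}\label{normal form}
H^mhH^{-m},\qquad\text{where }\ |m|+|h|_B=O(\log N)\ \text{ in one of the charts.}
\end{equation}
In particular, $\ell(g)=O(\log N)$ whenever $g$ is short. Conversely, cutting off shows that a diffeomorphism close to the identity is a product of two small diffeomorphisms, supported in the balls $2B$ of the two charts. So diffeomorphisms with $\ell(g)=O(1)$, such as rotations, are short.

\begin{lemma}\label{sphere}
Let $(g_s)$ be a tame family of diffeomorphisms of $S^n$. Then $g_s=c_sr_s$, where each $c_s$ is short and $(r_s)$ is a tame family with polynomial support in the chart centred at $-o$. Moreover, if $g_0=\id$, then $g_1$ is short.
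\end{lemma}

\begin{proof}
Consider the linear map of $\R^{n+1}$ that sends $o$ to $g_s(o)$ and equals $Dg_s(o)$ on $o^\perp$, and let $Q_se^{Y_s}$ be its polar decomposition. Then $Q_s$ and $Y_s$ are tame in $s$, $\norm{Y_s}=O(\log N)$, and $Q_s\inv g_s$ fixes $o$ with derivative $e^{Y_s}$. In the chart centred at $o$, identified with $o^\perp$, let $L_s$ be the time one map of $\chi(x)Y_sx$. It is short, and the family $(L_s)$ is tame by Gr\"onwall's inequality.

The map $e_s=L_s\inv Q_s\inv g_s$ is tangent to the identity at $o$. So, for a moderate $w$, the maps $b_s=\id+\chi(x/w)(e_s-\id)$ are small and form a tame family. Now put $c_s=Q_sL_sb_s$ and $r_s=b_s\inv e_s$. As $r_s$ is the identity on the ball of radius $w$ about $o$, it has polynomial support and is tame in the other chart. Finally, if $g_0=\id$, then $r_0=\id$, and Corollary \ref{isotopies} shows that $r_1$ is short.
\end{proof}

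\subsection{Bi-Lipschitz factorisation}
If bi-Lipschitz factors are allowed, no isotopy is needed. We can instead repeat the diffeomorphism infinitely often, a device that also appears in \cite{anderson, FM}.

\begin{proof}[Proof of Theorem \ref{factorisation}]
Every element of $U$ is a product of $O(1/\eps)$ maps that are $(1+\eps)$-bi-Lipschitz. So we may discard factors with $\ell=O(\log N)$. Mollifying $g$ at a sufficiently small moderate scale changes it by an element of $U$ and makes it tame. Applying Lemma \ref{sphere} to a constant family and conjugating by a power of $H$, we are left with a tame diffeomorphism $r$ of $\R^n$ supported in $B$. Write
$$
r=\prod_{j\geqslant 0\text{ even}}h^{(j)}\cdot\prod_{j\geqslant 1\text{ odd}}h^{(j)},\qquad h=r\,(r^{(1)})\inv.
$$
The diffeomorphism $h=[r,T]$ is short by Corollary \ref{commutators}, say $|h|_{PB}=O(\log N)$ with $P$ polynomial.

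We claim that each infinite product is a composition of $O(\log N)$ diffeomorphisms $u$ of $\R^n$, not necessarily compactly supported, with $\norm{Du-I}_\infty\leqslant\frac12$. For $j$ of fixed parity, the $h^{(j)}$ are supported in the disjoint slabs $3j-1\leqslant x_1\leqslant3j+4$. Take a shear $x_2\mapsto x_2+\phi(x_1)$ with polynomial Lipschitz constant so that $\phi=2Pj$ on the $j$th slab. After conjugating by it, the words for the $h^{(j)}$ are supported in disjoint balls and can be multiplied letter by letter. The shear and its inverse are conjugates of maps $u$ as above by a tame positive diagonal matrix, and such a matrix is a product of $O(\log N)$ matrices close to $I$. This proves the claim.

Subdividing the isotopies $\id+s(u-\id)$, we write $r$ as a product of $O(\eps\inv\log N)$ maps of $\R^n$ that are $(1+\eps)^{1/3}$-bi-Lipschitz. Composing the factors with translations, we arrange that they all fix $0$, at the cost of one final translation by $r(0)\in B$, which has $\ell=O(1)$. Lastly, an $L$-bi-Lipschitz map of $\R^n$ fixing $0$ extends to an $L^3$-bi-Lipschitz map of $S^n$, as one reads off from the formula $2|x-x'|/\sqrt{(1+|x|^2)(1+|x'|^2)}$ for the chordal metric.
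\end{proof}

\section{Iterates of $C^1$ diffeomorphisms}
The results so far concern maps that are nearly affine at a moderate scale. The iterates of a $C^1$ diffeomorphism need not be of this kind, as the modulus of continuity of the derivative is arbitrary. We shall therefore split an iterate into a tame part and a remainder. The remainder need not be close to the identity in the $C^1$ topology. However, it moves points so little that it can be cut into pieces, each of which is then read off along a single orbit.

\begin{thm}\label{iterates}
Let $F\in\Diff_0^1(S^n)$ and $K=K(F)$. For all sufficiently large $k$, the diffeomorphism $F^k$ is short with respect to $N=(2K)^k$, with constants depending only on $n$.
\end{thm}

\begin{proof}
Set $\sigma=N^{-10}$ and $\delta=N^{-2}$.

We begin with the tame part. Choose a continuous path $(F_s)$ in $\Diff_0^1(S^n)$ from $\id$ to $F$, constant near its ends, and mollify it at scale $\sigma$. That is, regarding $F_s$ as a map to $\R^{n+1}$, convolve in $s$, average $F_s\circ Q$ over $Q\in{\rm SO}(n+1)$ against a smooth conjugation-invariant kernel of width $\sigma$, and project radially to the sphere. The result $(f_s)$ has derivatives of order $r$ at most $C_r\sigma^{-r}$ and satisfies $f_0=\id$. As $k\to\infty$, we have $f_s\to F_s$ in the $C^1$ topology, uniformly in $s$. So, for large $k$, the $f_s$ are diffeomorphisms with $K(f_s)\leqslant N$, and $f=f_1$ satisfies
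$$
K(f)\leqslant2K,\qquad \sup_xd(fx,Fx)=O(K\sigma).
$$
Thus $K(f^j)\leqslant N$ for $j\leqslant k$. By the chain rule, the norm of the $r$th derivative of $f^{j+1}$ is at most $2K$ times that of $f^j$, plus a fixed polynomial in the norms of the derivatives of $f$ and of the lower derivatives of $f^j$. Induction on $r$ shows that the $f^j$, $j\leqslant k$, are tame. Concatenating the paths $f_sf^j$ for $0\leqslant j<k$ then gives a tame family from $\id$ to $f^k$. By Lemma \ref{sphere}, $f^k$ is short.

It remains to treat $f^{-k}F^k$. Write $f\inv F(x)=\exp_xV(x)$, where $V$ is a $C^1$ vector field with $\norm V_\infty=O(N^{-8})$ and $\norm V_{C^1}\to0$ as $k\to\infty$. For a smooth function $\psi\colon S^n\to[0,1]$ with gradient $O(1/\delta)$, define
$$
v_j(x)=\exp_x\big(\psi(f^{-j}x)V(x)\big),\qquad u_j=f^{-j}v_jf^j,\qquad E_\psi=u_{k-1}\cdots u_1u_0.
$$
The gradient of $\psi\circ f^{-j}$ is $O(N^3)$. Hence the $v_j$ tend to the identity in the $C^1$ topology, uniformly in $j$ and $\psi$, and are diffeomorphisms for large $k$. Observe that $E_0=\id$ and $E_1=f^{-k}F^k$. Moreover, $u_j$ moves points by $O(N^{-7})$, and $u_j(x)$ depends on $\psi$ only through $\psi(x)$. As $k\leqslant N$, it follows that
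\begin{equation}\label{locality}
\begin{gathered}
\text{$E_\psi$ moves points by $O(N^{-6})$, and $E_\psi^{\pm1}(x)$ depends only}\\
\text{on the values of $\psi$ within distance $O(N^{-6})$ of $x$.}
\end{gathered}
\end{equation}

We claim that, if $\psi$ is supported within distance $O(\delta)$ of a point $x_0$ in the ball $3B$ of one of the charts, then $E_\psi$ is short in that chart. To see this, let $x_j=f^jx_0$. Choose for each $j$ one of the two charts in which $x_j\in 3B$, using the given one for $j=0$, and translate it to obtain coordinates $\phi_j$ with $\phi_j(x_j)=0$. The maps $G_j=\phi_{j+1}f\phi_j\inv$ fix $0$ and $\norm{DG_j(0)^{\pm1}}=O(K)$. Taking both charts positively oriented, we also have $\det DG_j(0)>0$.

Since $DF$ is uniformly continuous and $f\to F$ in the $C^1$ topology, the matrices $DG_j(0)\inv DG_j(x)$ are as close to $I$ as we wish on a neighbourhood of $0$ independent of $j$, $x_0$ and large $k$. So there is $\nu>0$, depending only on $F$, for which $DG_j(0)\inv G_j$ agrees on $\nu B$ with a small diffeomorphism supported in $B$. By (\ref{linear}), and decreasing $\nu$ if necessary, $G_j$ agrees on $\nu B$ with some $\hat G_j$ satisfying $|\hat G_j|_B=O(\log2K)$.

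Now, $f^j({\rm supp}\,\psi)$ lies within $O(N\delta)=O(1/N)$ of $x_j$. So, for large $k$, the product $P_j=\hat G_{j-1}\cdots\hat G_0$ agrees with $\phi_jf^j\phi_0\inv$ on $\phi_0({\rm supp}\,\psi)$, while $\hat v_j=\phi_jv_j\phi_j\inv$ is small and supported in $B$. Consequently, $\phi_0u_j\phi_0\inv=P_j\inv\hat v_jP_j$, and the product telescopes:
$$
\phi_0E_\psi\phi_0\inv=P_k\inv\cdot\hat G_{k-1}\hat v_{k-1}\cdots\hat G_0\hat v_0.
$$
This is a word of length $O(k\log2K)=O(\log N)$, which proves the claim.

Finally, take a fixed partition of unity subordinate to the balls $2B$ of the two charts. Multiply its two members by the functions $\theta(x/\delta-i)$, $i\in\Z^n$, in the respective charts, and add up the resulting functions according to the chart and the class of $i$ modulo $10$. This gives a partition of unity with $p=2\cdot10^n$ members. Let $0=\psi_0,\psi_1,\ldots,\psi_p=1$ be its partial sums, so that
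$$
f^{-k}F^k=(E_{\psi_0}\inv E_{\psi_1})\cdots(E_{\psi_{p-1}}\inv E_{\psi_p}).
$$
In one of the charts, $\psi_l-\psi_{l-1}$ is supported in cubes $z+[-\delta,\delta]^n$ with centres in a coset of $10\delta\Z^n$. By (\ref{locality}), $E_{\psi_{l-1}}\inv E_{\psi_l}$ is thus a product of diffeomorphisms supported in the separated cubes $z+[-2\delta,2\delta]^n$. Again by (\ref{locality}), the factor at $z$ equals $E_{\zeta\psi_{l-1}}\inv E_{\zeta\psi_l}$, where $\zeta(x)=\chi((x-z)/3\delta)$. It is short by the claim. Lemma \ref{parallel} now shows that each $E_{\psi_{l-1}}\inv E_{\psi_l}$ is short, and therefore so is $F^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{translation}]
The lower bound holds because $\log K\leqslant C\ell$. By Theorem \ref{iterates}, we have $\tau(F)\leqslant C\log2K(F)$ for every $F\in\Diff_0^1(S^n)$. Applying this to the powers of $f$ gives
$$
\tau(f)=\frac{\tau(f^q)}q\leqslant C\,\frac{\log2K(f^q)}q,
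$$
and the right hand side tends to $C\lambda(f)$.
\end{proof}

\section{Finitely generated subgroups}
To obtain distortion, we must express long words in small diffeomorphisms using only finitely many generators. Storing infinitely many diffeomorphisms in disjoint shrinking balls and retrieving them by commutators is the technique of \cite{CF, avila, militon}. What we need in addition is that the cost be linear in the length of the word. We use J. Mather's theorem \cite{mather} that the identity component of the group of compactly supported $C^r$ diffeomorphisms of $\R^n$ is perfect for $1\leqslant r\leqslant n$.

\begin{lemma}\label{perfect}
There is a constant $C$ so that every small diffeomorphism supported in $B$ is a product of at most $C$ commutators $[a,b]$ with $|a|_{2B},|b|_{2B}\leqslant C$.
\end{lemma}

\begin{proof}
The set $\mathcal G=\{h: |h|_B<\infty\}$ is an open subgroup of the Polish group of $C^1$ diffeomorphisms supported in $B$. Let $X_p$ consist of the $h\in\mathcal G$ that are products of $p$ commutators $[a,b]$ with $|a|_{2B},|b|_{2B}\leqslant p$. These sets are analytic and, by Mather's theorem applied in the interior of $2B$, they cover $\mathcal G$. So some $X_p$ is non-meagre, and Pettis' theorem (Theorem 9.9 \cite{kechris}) shows that $X_p\inv X_p$ is an identity neighbourhood. Now, if $h$ is small and $h_s=\id+s(h-\id)$, then
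\begin{equation}\label{subdivision}
\norm{D(h_{s+\eps}h_s\inv)-I}_\infty\leqslant\eps.
\end{equation}
Hence $h$ is a product of boundedly many elements of $X_p\inv X_p$.
\end{proof}

\begin{prop}\label{encoding}
Suppose $h_1,h_2,\ldots$ satisfy $|h_i|_B\leqslant J_i$ in one of the charts, for integers $J_i\geqslant1$. Then there are a finite $S\subseteq\Diff_0^1(S^n)$ and a constant $C$ so that $h_i\in\langle S\rangle$ and $|h_i|_S\leqslant CiJ_i$ for all $i$.
\end{prop}

\begin{proof}
We first find elements $\hat h_i$ of word length $O(iJ_i)$ that merely agree with $h_i$ on $B$. By (\ref{subdivision}), we can write $h_i=s_p\cdots s_1$, where $p=4iJ_i$, the $s_j$ are supported in $B$ and $\norm{Ds_j-I}_\infty\leqslant1/4i$. Let $\Phi_i=\prod_{j=1}^ps_j^{(j)}$. Choose also a diffeomorphism $T_i$ that agrees with the translation by $3e_1$ on $(3p+1)B$, is supported in a ball of radius $O(p)$ and satisfies $\norm{DT_i-I}_\infty\leqslant1/4i$. Then
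$$
T_i^{-p}(\Phi_iT_i)^p=h_i\quad\text{on }B.
$$
For some $m=O(\log p)$, the affine map $d_i(x)=2^{-i}(e_1+2^{-m}x)$ sends a ball about $0$ containing the supports of $\Phi_i$ and $T_i$ into the ball of radius $2^{-i-2}$ about $2^{-i}e_1$. The latter balls are pairwise disjoint, so
$$
\boldsymbol\Phi=\prod_id_i\Phi_id_i\inv\qquad\text{and}\qquad{\bf T}=\prod_id_iT_id_i\inv
$$
converge in the $C^1$ topology to small diffeomorphisms. Each $d_i$ is a word of length $O(i+\log p)$ in $H$ and the translation by $e_1$. We may thus take $\hat h_i=d_i\inv{\bf T}^{-p}(\boldsymbol\Phi{\bf T})^pd_i$.

Next, suppose $|a_i|_{B_i},|b_i|_{B_i}=O(J_i)$, where $B_i$ is a ball of radius $O(J_i)$ about $0$. We claim that the commutators $[a_i,b_i]$ have word length $O(iJ_i)$ with respect to some finite set. Conjugating by $H^m$ with $|m|=O(\log2J_i)$, we may replace $B_i$ by a fixed ball $B'\subseteq B$ that is disjoint from its image under a fixed $y$ with $|y|_B<\infty$. Let $\hat a_i$ and $\hat b_i$ be given by the first paragraph. As $y$ and $[a_i,y]$ are supported in $B$, we have
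$$
[a_i,b_i]=[[a_i,y],b_i]=[[\hat a_i,y],\hat b_i],
$$
which proves the claim. By Lemma \ref{perfect} and the claim with $J_i=1$, the terms of any sequence of small diffeomorphisms supported in $B$ have word length $O(i)$ with respect to some finite set.

Finally, apply (\ref{conveyor}) to the partial products of a word of length $J_i$ for $h_i$. This gives
$$
h_i=T^{-J_i}\,\Phi\,[R,T]\inv\,T^{J_i},
$$
where $\Phi$ and $T$ are small and $R$, multiplied letter by letter, is a product of $J_i$ small diffeomorphisms. All of these are supported in a ball of radius $O(J_i)$, which we rescale into $B$ by a power of $H$. Then $\Phi$ and $T$ have word length $O(i)$ and $[R,T]$ has word length $O(iJ_i)$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distortion}]
(1) We already know that distortion implies $\lambda(f)=0$. Conversely, suppose $\lambda(f)=0$. For each $i$, choose $q$ with $\log2K(f^q)\leqslant q/i^2$ and apply Theorem \ref{iterates} to $f^q$. We obtain an integer $k_i\geqslant i^2$ so that $f^{k_i}$ is a product of boundedly many factors of the form (\ref{normal form}), with $\log N\leqslant k_i/i^2$. Inserting trivial factors, we may suppose that their number and the order of their charts do not depend on $i$. Applying Proposition \ref{encoding} to each of the resulting finitely many sequences gives a finite $S\ni f$ with
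$$
|f^{k_i}|_S=O(k_i/i).
$$
So $f$ is distorted.

(2) The limit does not depend on $x$, so fix $x$ and let $L(g)=d(gx,x)$, which is symmetric and subadditive. In either chart, there is a constant $C$ with $L(h)\leqslant C|h|_B$ for all $h$. For otherwise, we could choose $h_i$ with $L(h_i)>i^2|h_i|_B$, whereas Proposition \ref{encoding} gives $L(h_i)\leqslant Ci|h_i|_B\max_SL$. It follows from (\ref{normal form}) that $L$ is at most a constant multiple of $\log N$ on short diffeomorphisms. We conclude as in the proof of Theorem \ref{translation}, with $L$ in place of $\ell$.
\end{proof}

\section{Computing translation lengths}
We end with some examples, which in particular show that distorted diffeomorphisms may be far from recurrent.

\begin{exa}[Twist maps]
View $S^n$ as the unit sphere of $\C\times\R^{n-1}$. For a $C^1$ function $\beta$ on $\R^{n-1}$ that is not constant on the unit ball, let
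$$
f(z,y)=(e^{i\beta(y)}z,y).
$$
Then $f$ preserves volume and $K(f^k)$ grows linearly. So the powers of $f$ leave every bounded set of $\Diff_0^1(S^n)$, but $\lambda(f)=0$. For $n\geqslant4$, it follows that $\tau(f)=0$ and that $f$ is distorted.

For $n=2$, some power of $f$ has a circle of fixed points without being the identity. Franks and Handel \cite{FH} proved that, for a distorted element of $\Diff_0^1(S^2)$ with at least three fixed points, all invariant probability measures are supported on the fixed point set. So here $f$ is undistorted, and the restriction on the dimension in Theorem \ref{distortion} cannot simply be dropped.
\end{exa}

\begin{exa}[Embedded flows]
Let $(\phi^s)$ be the flow of a $C^1$ vector field on a closed manifold $Y$ and suppose $Y\times\R^d$ is embedded as an open subset of $S^n$, where $d\geqslant 1$. Define $f(y,v)=(\phi^{\chi(v)}y,v)$ and extend by the identity. Since $f^k(y,v)=(\phi^{k\chi(v)}y,v)$, we have $\lambda(f)=\lambda(\phi^1)$. So $\tau(f)$ is comparable to $\lambda(\phi^1)$, with constants independent of $Y$, of the flow and of the embedding.

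For instance, the unit tangent bundle of a closed orientable hyperbolic surface embeds in $S^7$ with trivial normal bundle. Its geodesic flow gives an undistorted diffeomorphism. Its horocycle flow has polynomially growing derivatives and so gives a distorted diffeomorphism, which is mixing on an invariant submanifold.
\end{exa}

\end{document}
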